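\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{method}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral inequalities for unfitted discretizations]{Spectral inequalities and uniform heat controllability for unfitted discretizations on curved domains}
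\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the null controllability of space discretizations of the heat equation. For finite differences on a box, the Lebeau--Robbiano spectral inequality is known to hold uniformly for the discrete eigenvalues below a small multiple of $h^{-2}$. The available proofs need a boundary made of grid planes. We prove the inequality in the same range on every bounded $C^{1,\alpha}$ domain cut out of a Cartesian grid, in any dimension. The proof uses an interior Carleman estimate only, and the treatment of the boundary enters through stability bounds alone. The result covers the standard finite difference Laplacian on a staircase domain and unfitted finite elements of any order, with Dirichlet or Neumann conditions and with constants that do not depend on the cuts. We deduce that controls of cost $Ce^{C/T}$, supported in an arbitrary open set, reduce the discrete state by a factor $Ce^{C/T}e^{-cT/h^2}$. Both the spectral range and the order of this remainder are optimal on the disc.
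\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

The heat equation on a smooth bounded domain $\Omega$ can be driven to rest, in any time, by a source supported in any open set $\omega\subset\Omega$ \cite{LR,FI}. One way to prove this is through the \emph{spectral inequality}
\begin{equation}\label{eq:LR}
\|u\|_{L^2(\Omega)}\le Ce^{C\sqrt\lambda}\,\|u\|_{L^2(\omega)},
\end{equation}
valid for all sums $u$ of eigenfunctions of the Laplacian with eigenvalues at most $\lambda$ \cite{LZ,JL}. In order to compute controls, one needs a version of this property that is uniform with respect to the mesh size $h$.

Discretization does not preserve null controllability. An example of Kavian, reported in \cite{Zua}, gives an eigenvector of the five-point Laplacian on a square that has eigenvalue $4h^{-2}$ and vanishes off the diagonal. The most that can be expected in general is thus \eqref{eq:LR} for $\lambda\le\varepsilon h^{-2}$, and uniformly bounded controls that leave a remainder $e^{-c/h^2}$.

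Boyer, Hubert and Le Rousseau \cite{BHL1,BHL2} proved these two statements for finite differences on intervals and boxes, allowing variable coefficients and smoothly graded tensor grids. Parabolic Carleman estimates in the same geometry are given in \cite{BL}. These works rely on summation by parts up to a boundary made of grid planes. Where there is no boundary, three-ball inequalities are available on $h\Z^d$ \cite{FRRS} and on some periodic graphs \cite{BFJ}, and spectral inequalities up to order $h^{-2}$ on the whole lattice \cite{BJW}. For general geometries, Labb\'e and Tr\'elat \cite{LT} obtained bounded controls with a remainder that is a power of $h$. More recently, L\"u and Wang \cite{LW1,LW2} transferred continuous Carleman estimates to conforming $P_1$ elements on shape-regular meshes and to Cartesian differences on boxes. We refer to \cite{Zua,Boy} for the general problem of going beyond Cartesian geometries. To our knowledge, the spectral inequality in the range $\lambda\le\varepsilon h^{-2}$ has remained open on curved domains, even for the five-point Laplacian on a disc.

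In this work, we solve this problem for Cartesian discretizations of the Laplacian on all bounded $C^{1,\alpha}$ domains. We prove \eqref{eq:LR} uniformly for $\lambda\le\varepsilon h^{-2}$ (Th.~\ref{th:abs} and Th.~\ref{th:sch}), and we deduce the optimal controllability result (Th.~\ref{th:con}). The schemes include finite differences on $\Omega\cap h\Z^d$ and unfitted finite element (FE) methods of arbitrary order with consistent mass matrix, in particular the aggregated FE method of Badia, Verdugo and Mart\'in \cite{BVM,BMV}.

The difficulty is that a cut boundary is irregular at the scale of the grid, so the boundary terms of a discrete Carleman estimate have no evident sign. Our proof does not produce such terms. We cut off at a distance of order $\tau^{-1}$ from the boundary, where $\tau$ is the Carleman parameter. We add to the weight a logarithmic term that compensates the size of the resulting commutator. The commutator is then absorbed, because the values of a low-frequency function in a thin layer are controlled by its interior values. A determinant reduces every periodic scheme to one scalar difference equation, so a single Carleman estimate serves for all orders.

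Several ingredients are classical. Our proof of the Carleman estimate follows H\"ormander's localization method \cite{Hor}. Gaining strength from a convexified weight is a standard device, see, e.g., \cite{KT}. The extension in an auxiliary variable comes from \cite{LR,LZ,JL}, and the passage to controllability from \cite{LR,Mil}. In the continuous setting, a cut-off at a frequency-dependent distance from the boundary, combined with a lower bound on the remaining mass, is used in \cite{Deg} for degenerate elliptic operators.

The paper is organized as follows. The problem is stated in Sect.~\ref{sec:pro}, and periodic grid operators are introduced in Sect.~\ref{sec:gri}. The unfitted schemes are defined in Sect.~\ref{sec:unf}. Sect.~\ref{sec:ana} contains the analysis. We prove the Carleman estimate in Sect.~\ref{ssec:car} and the spectral inequality, under an abstract assumption, in Sect.~\ref{ssec:abs}. The assumption is checked in Sect.~\ref{ssec:sch}. Controllability and optimality are treated in Sects.~\ref{ssec:con} and \ref{ssec:opt}. Conclusions follow in Sect.~\ref{sec:end}.

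\section{Problem statement}\label{sec:pro}

Let $\Omega\subset\R^d$ be a bounded connected open set with boundary $\Gamma$ of class $C^{1,\alpha}$, $0<\alpha<1$. We write
\[
\dd(x)\doteq\dist(x,\R^d\setminus\Omega),\qquad \Omega_r\doteq\{x:\dd(x)>r\}.
\]
For each mesh size $h$, a discretization consists of a finite-dimensional real space $V_h$, a scalar product $(\cdot,\cdot)_h$ with norm $\|\cdot\|_h$, and a symmetric positive semidefinite form $a_h$. We define
\[
(A_hu,v)_h\doteq a_h(u,v),\qquad \|u\|_{1,h}^2\doteq\|u\|_h^2+a_h(u,u).
\]
The span of the eigenvectors of $A_h$ with eigenvalues at most $\lambda$ is denoted by $E_h(\lambda)$.

Let $\omega\subset\Omega$ be open and nonempty, and let $\cR_h:V_h\to Y_h$ be the restriction to $\omega$, specified in Sect.~\ref{sec:unf}. It satisfies $\|\cR_hu\|_{Y_h}\le\|u\|_h$. The semi-discrete controlled heat equation reads
\begin{equation}\label{eq:heat}
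y'+A_hy=\cR_h^*v\quad\text{in }(0,T),\qquad y(0)=y_0\in V_h.
\end{equation}
We seek controls $v\in L^2(0,T;Y_h)$ that are bounded uniformly in $h$ and make $y(T)$ as small as possible.

We write $X\lesssim Y$ for $X\le CY$, and $X\eqsim Y$ when both $X\lesssim Y$ and $Y\lesssim X$. Constants may depend on $\Omega$, $\omega$ and the fixed parameters of the scheme. They never depend on $h$, on the frequency, on the Carleman parameter, or on how $\Gamma$ cuts the grid.

\section{Grid operators}\label{sec:gri}

We use the grids $h\Z^d$ and $h\Z^n$, where $n=d+1$. Points of $\R^n$ are written $z=(x,t)$. The forward differences are $D_jw(z)\doteq(w(z+he_j)-w(z))/h$. Their vector is $Dw$, and $D_t\doteq D_n$. The centered second difference in $t$ is $\Delta_t$. For a set $X\subset\R^d$ we put
\[
|w|_X^2\doteq h^d\sum_{x\in X\cap h\Z^d}|w(x)|^2,
\]
and similarly, with $h^n$, for $X\subset\R^n$.

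A \emph{stencil} is a pair of finitely supported families of real $\ell\times\ell$ matrices $(S_m,M_m)_{m\in\Z^d}$ with $S_{-m}=S_m^T$ and $M_{-m}=M_m^T$. It acts on $\R^\ell$-valued grid functions by $S\bu(x)\doteq\sum_mS_m\bu(x+hm)$, and likewise for $M$. The symbols $\widehat S(\theta)\doteq\sum_mS_me^{im\cdot\theta}$ and $\widehat M(\theta)$, $\theta\in[-\pi,\pi]^d$, are Hermitian.

\begin{definition}[Consistent stencil]\label{def:ste}
A stencil is consistent if $\widehat M(\theta)$ is positive definite for all $\theta$, and the eigenvalues $\beta_1\le\dots\le\beta_\ell$ of $\widehat M^{-1}\widehat S$ satisfy
\[
\beta_1(\theta)>0\ \text{ for }\theta\ne0,\qquad \beta_1(\theta)=|\theta|^2+o(|\theta|^2)\ \text{ as }\theta\to0,\qquad \beta_2(0)>0\ \text{ if }\ell\ge2.
\]
\end{definition}

\begin{lemma}[Scalar reduction]\label{lm:red}
Given a consistent stencil, there are $b\ge1$ and real numbers $q_m=q_{-m}$, $m\in\Z^n$, $|m|\le b$, with the following properties. The symbol $q(\theta)\doteq\sum_mq_me^{im\cdot\theta}$ satisfies
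\begin{equation}\label{eq:q}
q(\theta)=|\theta|^2+O(|\theta|^4),\qquad q>0\ \text{ on }[-\pi,\pi]^n\setminus\{0\}.
\end{equation}
Let $Q_hw(z)\doteq h^{-2}\sum_mq_mw(z+hm)$, acting componentwise. If $h^{-2}S\bU-M\Delta_t\bU=\bF$ at the grid points within distance $bh$ of $z$, then
\begin{equation}\label{eq:red}
|Q_h\bU(z)|\lesssim\sum_{|z'-z|\le bh}|\bF(z')|.
\end{equation}
\end{lemma}

\begin{proof}
The operator $P\doteq S-h^2M\Delta_t$ is a matrix whose entries are real polynomials in the grid translations, which commute. Applying its adjugate to $h^{-2}P\bU=\bF$ gives $h^{-2}(\det P)\bU=(\operatorname{adj}P)\bF$. With $\theta=(\theta',\theta_n)$, the symbol of $\det P$ is
\[
\det\widehat M(\theta')\prod_{j=1}^\ell\big(\beta_j(\theta')+2-2\cos\theta_n\big).
\]
It is real and has real coefficients, so it is even. By Def.~\ref{def:ste}, it is positive for $\theta\neq0$ and equals $c|\theta|^2+o(|\theta|^2)$ with $c>0$. We divide it by $c$ to obtain $q$. The remainder is of fourth order because $q$ is even and analytic.
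\end{proof}

For a $C^2$ function $\chi$ we have
\[
[Q_h,\chi]w(z)=h^{-2}\sum_mq_m\big(\chi(z+hm)-\chi(z)\big)\big(w(z+hm)-w(z)\big)+w(z)Q_h\chi(z).
\]
Since $q$ is even and $q(0)=0$, it follows that
\begin{equation}\label{eq:com}
|[Q_h,\chi]w(z)|\lesssim\sum_{|z'-z|\le bh}\big(\|\nabla\chi\|_\infty|Dw(z')|+\|\nabla^2\chi\|_\infty|w(z')|\big),
\end{equation}
where the suprema are taken over $B(z,bh)$.

\section{Unfitted discretizations}\label{sec:unf}

\subsection{Geometry of the boundary layer}

We need two elementary consequences of the regularity of $\Gamma$.

\begin{lemma}\label{lm:geo}
\textup{(i)} There are $\rho\in C^\infty(\Omega)$, $c_\Omega\ge1$ and $\rho_0\in(0,1)$ such that $c_\Omega^{-1}\dd\le\rho\le c_\Omega\dd$ in $\Omega$ and
\begin{equation}\label{eq:rho}
1\le|\nabla\rho|\le c_\Omega,\qquad|\nabla^2\rho|\le c_\Omega\rho^{\alpha-1},\qquad|\nabla^3\rho|\le c_\Omega\rho^{\alpha-2}\qquad\text{on }\{\rho<\rho_0\}.
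\end{equation}
\textup{(ii)} There are $s_1,c>0$ and finitely many open balls covering $\Gamma$, each with a direction $e\in\{\pm e_1,\dots,\pm e_d\}$, such that $\dd(x+se)\ge cs$ for all $x\in\Omega$ in the ball and $0\le s\le s_1$.
\end{lemma}

\begin{proof}
Take $g\in C^{1,\alpha}(\R^d)$ with $\Omega=\{g>0\}$ and $\nabla g\ne0$ on $\Gamma$. Then $g\eqsim\dd$ in $\Omega$. Near each point of $\Gamma$, we have $\nabla g\cdot e\gtrsim1$ for some signed coordinate direction $e$, which gives (ii).

For (i), let $\{\psi_j\}$ be a Whitney partition of unity of $\Omega$ \cite[Ch.~VI]{Ste}, and let $P_j$ be the affine Taylor polynomial of $g$ at the center of the $j$-th cube. Put $\tilde\rho\doteq\sum_j\psi_jP_j$. On the $j$-th cube, $\tilde\rho-P_j=\sum_i\psi_i(P_i-P_j)$, so its derivatives of order $k\le3$ are $O(\dd^{1+\alpha-k})$. Hence $\tilde\rho\eqsim\dd$ and $|\nabla\tilde\rho|\eqsim1$ near $\Gamma$. It remains to rescale $\tilde\rho$ and join it to a positive constant away from $\Gamma$.
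\end{proof}

\subsection{Finite difference schemes}

From now on $\kappa_0\ge1$ is fixed. The schemes below are standard in $\Omega_{\kappa_0h}$, and almost arbitrary in the remaining layer.

\begin{method}[Finite differences]\label{alg:fd}
Let $V_h$ be the space of functions on $\Omega\cap h\Z^d$, with $\|u\|_h\doteq|u|_\Omega$. Let
\[
a_h(u,v)\doteq h^{d-2}\sum_{\{x,x'\}}\big(u(x)-u(x')\big)\big(v(x)-v(x')\big)+b_h(u,v).
\]
The sum runs over the pairs of neighboring grid points of $\Omega$. The form $b_h$ is symmetric, positive semidefinite, and depends only on values at points outside $\Omega_{\kappa_0h}$. The operator $\cR_h$ is the restriction to $\omega\cap h\Z^d$, with norm $|\cdot|_\omega$.
\end{method}

The usual $(2d+1)$-point Dirichlet Laplacian corresponds to $b_h(u,v)=h^{d-2}\sum_xn(x)u(x)v(x)$, where $n(x)$ counts the neighbors of $x$ outside $\Omega$. Other nonnegative diagonal weights give the symmetric ghost-point scheme of \cite{Gib}, as well as Robin and mixed conditions. The choice $b_h=0$ gives the Neumann graph Laplacian.

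\subsection{Finite element spaces}

Let $k\ge1$, and let $\mathcal Q_k$ be the space of polynomials of degree at most $k$ in each variable. The \emph{cells} are the closed cubes of the grid $h\Z^d$.

\begin{method}[Finite elements]\label{alg:fe}
Let $V_h\subset H^1(\Omega)$ carry the scalar product of $L^2(\Omega)$, and let $\cR_h$ be the restriction to $Y_h\doteq L^2(\omega)$. We require the following properties.
\begin{enumerate}
\item[(F1)] Every $u\in V_h$ belongs to $\mathcal Q_k$ on each cell contained in $\Omega_{\kappa_0h}$.
\item[(F2)] Every $\mathcal Q_k$ Lagrange basis function $\phi$ of the grid with support in $\Omega_{\kappa_0h}$ belongs to $V_h$, and $a_h(u,\phi)=(\nabla u,\nabla\phi)_{L^2(\Omega)}$ for all $u\in V_h$.
\item[(F3)] $\|\nabla u\|_{L^2(\Omega)}\lesssim\|u\|_{1,h}$ for all $u\in V_h$.
\end{enumerate}
\end{method}

For Neumann conditions, one can take the restriction to $\Omega$ of the continuous $\mathcal Q_k$ space, with $a_h(u,v)=(\nabla u,\nabla v)_{L^2(\Omega)}$. Conforming methods on meshes that are deformed only within $O(h)$ of $\Gamma$ are also included.

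For Dirichlet conditions on a cut grid, we use the aggregated space of \cite{BVM}. Let $\Omega_{\rm in}$ be the union of the cells contained in $\Omega$, and $\Omega_{\rm act}$ the union of those that meet $\Omega$. Each node of $\Omega_{\rm act}\setminus\Omega_{\rm in}$ is assigned a cell of $\Omega_{\rm in}$ at distance $O(h)$, which is possible for small $h$ by Lem.~\ref{lm:geo}(ii). The value at that node is constrained to be the value of the polynomial of that cell. Functions in the resulting space satisfy
\[
\|\nabla u\|_{L^2(\Omega_{\rm act})}\lesssim\|\nabla u\|_{L^2(\Omega_{\rm in})}
\]
uniformly in the cuts \cite[Lem.~4.2]{BMV}. The form is Nitsche's,
\[
a_h(u,v)\doteq(\nabla u,\nabla v)_{L^2(\Omega)}-(\partial_\nu u,v)_{L^2(\Gamma)}-(u,\partial_\nu v)_{L^2(\Gamma)}+\gamma_Nh^{-1}(u,v)_{L^2(\Gamma)},
\]
with $\nu$ the outward normal. The part of $\Gamma$ in any cell has measure $O(h^{d-1})$, so $h\|\partial_\nu u\|^2_{L^2(\Gamma)}\lesssim\|\nabla u\|^2_{L^2(\Omega_{\rm act})}$. Hence $a_h(u,u)\ge\frac12\|\nabla u\|_{L^2(\Omega)}^2$ for a large fixed $\gamma_N$, which is (F3). Properties (F1) and (F2) hold for $\kappa_0$ large enough.

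\section{Numerical analysis}\label{sec:ana}

We first prove a Carleman estimate for $Q_h$ that allows the convexity of the weight to vary strongly from point to point. We then derive the spectral inequality from an abstract assumption, and check this assumption for Algs.~\ref{alg:fd} and \ref{alg:fe}.

\subsection{A Carleman estimate on the grid}\label{ssec:car}

In this subsection, constants depend only on $q$ and on the number $\Lambda\ge1$ below. For $\tau>0$ we write
\[
\mathcal E_\tau w\doteq\tau^2|w|^2+|Dw|^2.
\]

\begin{definition}[Pseudoconvex triple]\label{def:pse}
Let $N\in\R^n$, let $H$ be a real symmetric matrix, and let $\mu>0$. The triple $(N,H,\mu)$ is $(\tau,\Lambda)$-pseudoconvex if
\[
\Lambda^{-1}\tau\le|N|\le\Lambda\tau,\qquad-\mu I\le H\le\Lambda\mu I,\qquad HN\cdot N\ge5\mu|N|^2.
\]
\end{definition}

\begin{lemma}[Quadratic weights]\label{lm:qua}
There is $\varepsilon_0\in(0,1)$ with the following property. Let $(N,H,\mu)$ be $(\tau,\Lambda)$-pseudoconvex, let $R\ge1$, and assume that
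\[
\tau h\le\varepsilon_0,\qquad R^2\mu^{1/2}\le\varepsilon_0\tau.
\]
Let $\Phi\doteq N\cdot y+\frac12Hy\cdot y$, where $y\doteq z-z_0$. Then every grid function $w$ supported in $B(z_0,R\mu^{-1/2})$ satisfies
\[
\mu\sum_ze^{2\Phi}\mathcal E_\tau w\lesssim\sum_ze^{2\Phi}|Q_hw|^2,
\]
with a constant independent of $R$.
\end{lemma}

\begin{proof}
By scaling we may take $h=1$, so that $\tau\le\varepsilon_0$ and $\mu\le1$. Norms are those of $\ell^2(\Z^n)$, and $a(\mathsf D)$ denotes the Fourier multiplier with symbol $a$. Put $v\doteq e^\Phi w$ and $\|v\|_*^2\doteq\sum_z\mathcal E_\tau v$. In Fourier variables, $\|v\|_*^2$ corresponds to a weight comparable to $|\theta|^2+\tau^2$. Near the support of $v$ we have $|y|\lesssim R\mu^{-1/2}$, and so $|Hy|\lesssim R\mu^{1/2}\le\varepsilon_0\tau$. In particular $|\nabla\Phi|\lesssim\tau$ there, and $\sum_ze^{2\Phi}\mathcal E_\tau w\lesssim\|v\|_*^2$.

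The conjugated operator is
\[
e^\Phi Q_1w(z)=\sum_mq_me^{-N\cdot m}\,e^{-Hy\cdot m-\frac12Hm\cdot m}\,v(z+m).
\]
The second exponential equals $1-Hy\cdot m+O(R^2\mu)$. Let $p(\theta)\doteq q(\theta+iN)$ and $g_j\doteq i\partial_jp$, and define
\[
L\doteq p(\mathsf D)+L_1,\qquad L_1\doteq\sum_{j,k}H_{jk}\,y_k\,g_j(\mathsf D).
\]
Then
\begin{equation}\label{eq:rem}
\|e^\Phi Q_1w-Lv\|\lesssim R^2\mu\|v\|\le\varepsilon_0\mu^{1/2}\|v\|_*.
\end{equation}
By \eqref{eq:q}, $|g_j|\lesssim|\theta|+\tau$ on $[-\pi,\pi]^n$. Thus
\begin{equation}\label{eq:L1}
\|L_1v\|\lesssim R\mu^{1/2}\|v\|_*.
\end{equation}

Next, we use $\|Lv\|^2\ge\|Lv\|^2-\|L^*v\|^2=\langle[L^*,L]v,v\rangle$. From $[a(\mathsf D),y_k]=(-i\partial_ka)(\mathsf D)$ we obtain
\[
[L^*,L]=2\Pi(\mathsf D)+[L_1^*,L_1],\qquad\Pi\doteq\sum_{j,k}H_{jk}\,\partial_jp\,\overline{\partial_kp}.
\]
The last commutator is a sum, with coefficients $O(\mu^2)$, of the operators
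\[
[\bar g_j(\mathsf D)y_k,\,y_lg_i(\mathsf D)]=[\bar g_j(\mathsf D),y_l]\,y_k\,g_i(\mathsf D)+y_l\,\bar g_j(\mathsf D)\,[y_k,g_i(\mathsf D)].
\]
The two commutators on the right are bounded multipliers with finite stencil. Therefore
\begin{equation}\label{eq:L1c}
|\langle[L_1^*,L_1]v,v\rangle|\lesssim\mu^2R\mu^{-1/2}\|v\|_*\|v\|\le\varepsilon_0\mu\|v\|_*^2.
\end{equation}

We claim that, for $\varepsilon_0$ small and $C_1$ large,
\begin{equation}\label{eq:sym}
2\Pi(\theta)+C_1\mu\tau^{-2}|p(\theta)|^2\gtrsim\mu(|\theta|^2+\tau^2)\qquad\text{on }[-\pi,\pi]^n.
\end{equation}
If $|\theta|\le2|N|$, then $\nabla p=2(\theta+iN)+O(\tau^3)$, and Def.~\ref{def:pse} gives
\[
\Pi=4(H\theta\cdot\theta+HN\cdot N)+O(\mu\tau^4)\ge3\mu|N|^2.
\]
If $|\theta|\ge2|N|$, then $\operatorname{Re}p\gtrsim|\theta|^2$. Indeed, for $\theta$ in a fixed small neighborhood of the origin, $\operatorname{Re}p=|\theta|^2-|N|^2+O(|\theta|^4)$. Outside it, $p=q+O(\tau)$ and $q$ is bounded below. Hence $\tau^{-2}|p|^2\gtrsim|\theta|^2$, whereas $|\Pi|\lesssim\mu|\theta|^2$. This proves \eqref{eq:sym}.

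Combining \eqref{eq:L1}--\eqref{eq:sym} with Parseval's identity, we find
\[
\mu\|v\|_*^2\lesssim\|Lv\|^2+\varepsilon_0\mu\|v\|_*^2+\mu\tau^{-2}\big(\|Lv\|^2+R^2\mu\|v\|_*^2\big).
\]
Since $R^2\mu\tau^{-2}\le\varepsilon_0^2$, the result follows from \eqref{eq:rem} when $\varepsilon_0$ is small.
\end{proof}

\begin{lemma}[Slowly varying convexity]\label{lm:car}
There is $\varepsilon_1>0$ with the following property. Let $\cO\subset\R^n$ be open, $\Phi\in C^3(\cO)$, $\mu\in C^1(\cO)$ and $\tau h\le\varepsilon_1$. Assume that, at every point of $\cO$, the triple $(\nabla\Phi,\nabla^2\Phi,\mu)$ is $(\tau,\Lambda)$-pseudoconvex and
\begin{equation}\label{eq:slo}
\mu^{1/2}\le\varepsilon_1\tau,\qquad|\nabla\mu|+|\nabla^3\Phi|\le\varepsilon_1\mu^{3/2}.
\end{equation}
Let $w$ be a grid function with finite support in $\cO$ such that
\begin{equation}\label{eq:roo}
B\big(z,\varepsilon_1^{-1}\mu(z)^{-1/2}\big)\subset\cO\qquad\text{for all }z\in\supp w.
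\end{equation}
Then
\begin{equation}\label{eq:car}
\sum_{z\in\cO}\mu e^{2\Phi}\mathcal E_\tau w\lesssim\sum_{z\in\cO}e^{2\Phi}|Q_hw|^2.
\end{equation}
\end{lemma}

\begin{proof}
We take $\varepsilon_1\doteq R^{-4}$, with $R$ large and to be fixed. The length $s\doteq\mu^{-1/2}$ satisfies $|\nabla s|\le\varepsilon_1/2$ and $h\le\varepsilon_1^2s$. By Vitali's lemma, there are points $z_i\in\supp w$ such that, with $s_i\doteq s(z_i)$, the balls $B(z_i,Rs_i/20)$ are disjoint and the balls $B(z_i,Rs_i/4)$ cover $\supp w$. On $B_i\doteq B(z_i,2Rs_i)\subset\cO$ we have $s\eqsim s_i$. Hence the overlap of the $B_i$ is bounded in terms of $n$ only. Moreover, on $B_i$ the function $\Phi$ differs from its quadratic Taylor polynomial at $z_i$ by $O(\varepsilon_1R^3)=O(1)$.

Choose $\chi_i$ supported in $B(z_i,Rs_i)$, equal to one on $B(z_i,Rs_i/2)$, with $|\nabla^j\chi_i|\lesssim(Rs_i)^{-j}$ for $j\le2$. For large $R$, Lem.~\ref{lm:qua} applies to $\chi_iw$. The values of $e^\Phi$ at points within distance $bh$ are comparable, and $(Rs_i)^{-1}\le\tau$. Using \eqref{eq:com}, we get
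\[
\sum_{B_i}\mu e^{2\Phi}\mathcal E_\tau(\chi_iw)\lesssim\sum_{B_i}e^{2\Phi}|Q_hw|^2+R^{-2}\sum_{B_i}\mu e^{2\Phi}\mathcal E_\tau w,
\]
with a constant independent of $R$. At each point where $\mathcal E_\tau w\ne0$, we have $\mathcal E_\tau(\chi_iw)=\mathcal E_\tau w$ for some $i$. We sum over $i$ and fix $R$ so that the last term is absorbed.
\end{proof}

\subsection{An abstract spectral inequality}\label{ssec:abs}

The following assumption contains everything that we need to know about the scheme.

\begin{assumption}[Interior structure]\label{ass:main}
There are a consistent stencil, a number $\kappa\ge1$ that is at least the radius of the stencil, and linear maps $u\mapsto\bu$ from $V_h$ to the $\R^\ell$-valued functions on $\Omega_{\kappa h}\cap h\Z^d$. For all small $h$ and all $u\in V_h$, they satisfy:
\begin{enumerate}
\item[(A1)] If $f=A_hu$, then $h^{-2}S\bu=M\mathbf f$ at the grid points of $\Omega_{2\kappa h}$.
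\item[(A2)] $|\bu|_{\Omega_{\kappa h}}\lesssim\|u\|_h$ and $|D\bu|_{\Omega_{2\kappa h}}\lesssim\|u\|_{1,h}$.
\item[(A3)] $\|u\|_h\lesssim|\bu|_{\Omega_r}+r\|u\|_{1,h}$, uniformly for $r\ge\kappa h$.
\end{enumerate}
\end{assumption}

Throughout this subsection, Ass.~\ref{ass:main} is in force and $\omega_0$ is an open ball with closure in $\Omega$. We fix
\[
1\le\sigma\le h^{-1},\qquad u\in E_h(\sigma^2),\qquad\|u\|_h=1.
\]
First, we extend $u$ to the auxiliary variable $t$. Second, we propagate smallness from $\omega_0$ to compact sets. Finally, we approach $\Gamma$ up to a distance of order $\sigma^{-1}$.

\begin{lemma}[Extension]\label{lm:ext}
Let $\eta$ be the indicator function of $[0,1]$. There is $U:h\Z\to E_h(\sigma^2)$ such that $U(t)=0$ for $t\le0$, $-\Delta_tU+A_hU=-\eta u$, and
\begin{align}
\|U(t)\|_{1,h}+\|D_tU(t)\|_h&\lesssim e^{8\sigma}&&\text{for }t\le7,\label{eq:up}\\
\|U(t)\|_h\ge1,\qquad\|U(t)\|_{1,h}+\|D_tU(t)\|_h&\lesssim\sigma\|U(t)\|_h&&\text{for }t\ge2.\label{eq:low}
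\end{align}
\end{lemma}

\begin{proof}
Write $u=\sum_jc_j\varphi_j$ in an orthonormal basis of eigenvectors with eigenvalues $\lambda_j\le\sigma^2$. Define $k_j\in[0,\sigma]$ by $2\sinh(k_jh/2)=h\sqrt{\lambda_j}$. For $t\in h\Z$ let
\[
G_j(t)\doteq h\,\frac{\sinh(k_jt)}{\sinh(k_jh)}\quad\text{if }t\ge0,\qquad G_j(t)\doteq0\quad\text{if }t<0,
\]
with $G_j(t)=t$ for $t\ge0$ when $k_j=0$. Then $(\Delta_t-\lambda_j)G_j$ equals $1/h$ at $t=0$ and vanishes elsewhere. For $t\ge0$,
\[
t\le G_j(t)\le te^{k_jt},\qquad0\le D_tG_j(t)=\frac{\cosh(k_j(t+h/2))}{\cosh(k_jh/2)}\le e^{k_jt}.
\]
Since $k_jh\le1$, we also have $\sinh(k_jt)\lesssim k_jG_j(t)$. For $t\ge1$ this gives $e^{k_jt}\le2\sinh(k_jt)+1\lesssim\sigma G_j(t)$.

Put $a_j(t)\doteq h\sum_{s\in h\Z\cap[0,1]}G_j(t-s)$ and $U\doteq\sum_jc_ja_j\varphi_j$. The equation for $U$ holds. For $t\le7$, both $a_j$ and $D_ta_j$ are $O(e^{7\sigma})$. For $t\ge2$, we have $a_j\ge1$ and $0\le D_ta_j\lesssim\sigma a_j$. The bounds follow by orthogonality.
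\end{proof}

Let $\bU(x,t)$ denote the interior values of $U(t)$. By (A1), $h^{-2}S\bU-M\Delta_t\bU=-\eta M\bu$ in $\Omega_{2\kappa h}\times\R$. Let $\omega_1$ be the ball concentric with $\omega_0$ and of half its radius. Lem.~\ref{lm:red} gives a constant $\kappa_1\ge2\kappa$ such that, for small $h$,
\begin{equation}\label{eq:QU}
Q_h\bU=0\quad\text{in }\Omega_{\kappa_1h}\times(2,\infty),\qquad|Q_h\bU|_{\omega_1\times\R}\lesssim|\bu|_{\omega_0}.
\end{equation}
For $X\subset\R^n$ we write $\cN(X)^2\doteq|\bU|_X^2+|D\bU|_X^2$.

\begin{lemma}[Interior propagation]\label{lm:pro}
For every compact $X\subset\Omega\times(2,6)$ there is $C$, independent of $h$, $\sigma$ and $u$, such that
\begin{equation}\label{eq:pro}
\cN(X)\le C\big(e^{Cs}|\bu|_{\omega_0}+e^{8\sigma-s}\big)\qquad\text{for }1\le s\le(Ch)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We say that a set is \emph{reached} if it satisfies \eqref{eq:pro} for some $C$. Consider the connected open set
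\[
W\doteq\big(\omega_1\times(-1,6)\big)\cup\big(\Omega\times(2,6)\big).
\]
Let $B_r\doteq B(z_0,r)$, with $\overline{B_{5r}}\subset W$. For small $h$, (A2), \eqref{eq:up} and \eqref{eq:QU} give $\cN(B_{5r})\lesssim e^{8\sigma}$ and $|Q_h\bU|_{B_{5r}}\lesssim|\bu|_{\omega_0}$. Constants may depend on $z_0$ and $r$.

On $\cO\doteq\{r/8<|y|<5r\}$, $y=z-z_0$, we take $\Phi\doteq\tau|y|^{-4}$ and $\mu\doteq4\tau|y|^{-6}$. The gradient of $\Phi$ is radial. Its Hessian has the radial eigenvalue $5\mu$ and the tangential eigenvalue $-\mu$, so the triple is pseudoconvex with $\Lambda$ independent of $\tau$. Let $\chi$ be smooth, supported in $\{r/4\le|y|\le4r\}$ and equal to one on $\{r/2\le|y|\le3r\}$. Conditions \eqref{eq:slo} and \eqref{eq:roo} hold for $w=\chi\bU$ when $\tau$ is large. By \eqref{eq:com}, for small $h$ the commutator $[Q_h,\chi]\bU$ only involves points of $B_r$ and of $B_{5r}\setminus B_{5r/2}$. We apply \eqref{eq:car} and divide by the value of $e^{2\Phi}$ on $|y|=2r$. This yields constants $c,C,\tau_0>0$ such that
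\[
\cN(B_{2r})\lesssim e^{C\tau}\big(\cN(B_r)+|\bu|_{\omega_0}\big)+e^{8\sigma-c\tau}\qquad\text{for }\tau_0\le\tau\le(Ch)^{-1}.
\]
Suppose that $B_r$ is reached. Given $s\ge1$, take $\tau=\tau_0+s/c$, and use \eqref{eq:pro} for $B_r$ with $s+C\tau$ in place of $s$. We conclude that $B_{2r}$ is reached.

By repeated doubling, if some ball centered at $z_0\in W$ is reached, then so is the ball of radius $\frac13\dist(z_0,\partial W)$. The set of such centers is therefore open and closed in $W$. It is not empty, because $\bU=0$ for $t\le0$. Hence it equals $W$, and $X$ is covered by finitely many reached balls.
\end{proof}

The next lemma is the main step. We use the compact set $X_0\doteq\{\rho\ge r_0/2\}\times[3,5]$, where $r_0$ is fixed in the proof and depends only on $\Omega$.

\begin{lemma}[Propagation into the boundary layer]\label{lm:bou}
There is a constant $C_2$ such that
\begin{equation}\label{eq:bou}
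1\lesssim\tau^{1/2}\big(e^{16\sigma-\tau/18}+e^\tau\cN(X_0)^2\big)\qquad\text{for }C_2\sigma\le\tau\le(C_2h)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the weight.} Let $\gamma\doteq90c_\Omega/\alpha$. Fix $r_0\le1/216$ so that $4r_0\le\rho_0$ and $\gamma(1+\alpha)(4r_0)^\alpha\le1$. For $K\ge1$, to be chosen, put $r\doteq4K/\tau$. We take $\tau\ge9$ so large that $3r\le r_0$. Define
\[
f(s)\doteq\tau\big(s+\gamma s^{1+\alpha}\big)-K\log(\tau s),\qquad\Phi(x,t)\doteq f(\rho(x))-\frac\tau2(t-4)^2,\qquad\mu\doteq\frac{f''(\rho)}{30},
\]
on $\cO\doteq\{r/2<\rho<4r_0,\ |t-4|<1\}$. For $r/2<s<4r_0$ we have
\begin{equation}\label{eq:f}
\frac\tau2\le f'\le2\tau,\qquad f''=\gamma\alpha(1+\alpha)\tau s^{\alpha-1}+\frac K{s^2},\qquad|f'''|\le\frac{2f''}s,\qquad f\le2\tau s.
\end{equation}

Regard $\nabla\rho$ as a vector of $\R^n$, and let $N\doteq\nabla\Phi=f'\nabla\rho-\tau(t-4)e_n$. Then $\tau/2\le|N|\le3c_\Omega\tau$, and
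\[
\frac{(N\cdot\nabla\rho)^2}{|N|^2}\ge\frac{f'^2|\nabla\rho|^2}{f'^2|\nabla\rho|^2+\tau^2}\ge\frac15.
\]
The Hessian is
\[
\nabla^2\Phi=30\mu\,\nabla\rho\otimes\nabla\rho+H',\qquad H'\doteq f'\nabla^2\rho-\tau\,e_n\otimes e_n.
\]
By \eqref{eq:rho} and the choice of $\gamma$, the operator norm of $H'$ is at most $3c_\Omega\tau\rho^{\alpha-1}\le\mu$. Thus $\nabla^2\Phi\ge-\mu I$ and $\nabla^2\Phi\,N\cdot N\ge5\mu|N|^2$. The triple is pseudoconvex with $\Lambda=31c_\Omega^2$, which does not depend on $K$.

We have $\rho^{-1}\le(30\mu/K)^{1/2}$. With constants independent of $K$, \eqref{eq:rho} and \eqref{eq:f} give
\[
|\nabla\mu|+|\nabla^3\Phi|\lesssim\frac\mu\rho\lesssim K^{-1/2}\mu^{3/2},\qquad\frac\mu{\tau^2}\lesssim K^{\alpha-1}+K^{-1}.
\]
If $r\le\rho(x)\le2r_0$ and $|t-4|\le3/4$, then $\cO$ contains the ball with center $(x,t)$ and radius $\rho(x)/(2c_\Omega)$. This radius is at least a constant times $K^{1/2}\mu^{-1/2}$. We can therefore fix $K$ so that \eqref{eq:slo} holds, and \eqref{eq:roo} holds at all these points. From now on, constants may depend on $K$.

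\emph{Step 2: the cut-off.} Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\chi_2$ be smooth, equal to $1$ on $[-1/2,1/2]$ and supported in $[-3/4,3/4]$. Set
\[
\chi\doteq\chi_1(\rho/r)\,\big(1-\chi_1(\rho/r_0)\big)\,\chi_2(t-4).
\]
By \eqref{eq:rho}, $|\nabla^j\chi|\lesssim\tau^j$ for $j\le2$. When $\tau h$ is small, $\cO\subset\Omega_{\kappa_1h}\times(2,6)$, so $Q_h(\chi\bU)=[Q_h,\chi]\bU$ by \eqref{eq:QU}. Lem.~\ref{lm:car} and \eqref{eq:com} then give
\begin{equation}\label{eq:Z}
\tau^{-2}h^n\sum_{\cO}\mu e^{2\Phi}|\chi\bU|^2\lesssim\tau^{-2}h^n\sum_{Z_1\cup Z_2\cup Z_3}e^{2\Phi}\mathcal E_\tau\bU,
\end{equation}
where
\begin{align*}
Z_1&\doteq\{r/2<\rho<3r,\ |t-4|\le1/3\},\\
Z_2&\doteq\{r_0/2<\rho<3r_0,\ |t-4|\le1/3\},\\
Z_3&\doteq\{r/2<\rho<3r_0,\ 1/3<|t-4|<1\}.
\end{align*}
Let us introduce
\[
J\doteq h\Z\cap[4-\tfrac13,4+\tfrac13],\qquad w_\tau(t)\doteq he^{-\tau(t-4)^2},\qquad I\doteq\sum_{t\in J}w_\tau(t)\|U(t)\|_h^2.
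\]
For $\tau\ge\sigma$ and $t\ge2$, (A2) and \eqref{eq:low} imply
\[
\tau^{-2}h^d\sum_{x\in\Omega_{2\kappa h}}\mathcal E_\tau\bU(x,t)\lesssim\|U(t)\|_h^2.
\]
On $Z_1$ we have $f\le24K$, so this set contributes $O(I)$ to the right-hand side of \eqref{eq:Z}. On $Z_2\cup Z_3$ we have $2f\le12\tau r_0\le\tau/18$. Hence $Z_2$ contributes $O(e^\tau\cN(X_0)^2)$. On $Z_3$ we have $2\Phi\le\tau/18-\tau/9$, and by \eqref{eq:up} this set contributes $O(e^{16\sigma-\tau/18})$.

For the left-hand side of \eqref{eq:Z}, we note that
\[
\tau^{-2}\mu e^{2f(\rho)}\gtrsim\Theta(\tau\rho),\qquad\Theta(s)\doteq s^{-2K-2}e^{2s}.
\]
The function $\Theta$ increases to infinity for $s\ge K+1$. For any $L\ge8K$, we have $\chi=1$ where $L/\tau\le\rho\le r_0$ and $t\in J$. The points with $\rho>r_0$ and $t\in J$ lie in $X_0$. Therefore
\begin{equation}\label{eq:Th}
\sum_{t\in J}w_\tau(t)\,|\bU(\cdot,t)|^2_{\{\rho\ge L/\tau\}}\lesssim\frac1{\Theta(L)}\big(I+e^{16\sigma-\tau/18}+e^\tau\cN(X_0)^2\big)+\cN(X_0)^2,
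\end{equation}
with a constant independent of $L$.

\emph{Step 3: absorption.} We apply (A3) to $U(t)$ with the radius $c_\Omega L/\tau$, which is at least $\kappa h$ when $\tau h$ is small. Using \eqref{eq:low}, we obtain
\[
\|U(t)\|_h\lesssim|\bU(\cdot,t)|_{\{\rho\ge L/\tau\}}+\frac{L\sigma}\tau\|U(t)\|_h,\qquad t\in J,
\]
again with a constant independent of $L$. If $\tau$ is at least a large fixed multiple of $L\sigma$, the last term is absorbed. The left-hand side of \eqref{eq:Th} is then bounded below by a constant times $I$, and this constant does not depend on $L$. We now fix $L$ so large that the term $I/\Theta(L)$ is absorbed too. It follows that
\[
I\lesssim e^{16\sigma-\tau/18}+e^\tau\cN(X_0)^2.
\]
Finally, $\|U(t)\|_h\ge1$ on $J$ and $h\le\tau^{-1}$, so that $I\gtrsim\tau^{-1/2}$. Since $\sigma\ge1$, all the restrictions on $\tau$ and $h$ are met when $C_2$ is large.
\end{proof}

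\begin{theorem}\label{th:abs}
Let $\Omega$ be a bounded connected $C^{1,\alpha}$ domain, let $\omega_0$ be an open ball with closure in $\Omega$, and let Ass.~\ref{ass:main} hold. There are $\varepsilon,h_0,C>0$ such that, for $h\le h_0$ and $0\le\lambda\le\varepsilon h^{-2}$,
\[
\|u\|_h\le Ce^{C\sqrt\lambda}\,|\bu|_{\omega_0}\qquad\text{for all }u\in E_h(\lambda).
\]
\end{theorem}

\begin{proof}
Let $\|u\|_h=1$, $\sigma\doteq\max(1,\sqrt\lambda)$ and $\tau\doteq C_3\sigma$, where $C_3\ge\max(C_2,576)$. Then $16\sigma\le\tau/36$. If $\tau h$ is small, we can combine \eqref{eq:bou} with \eqref{eq:pro} for $X=X_0$ and $s=\tau$. We get
\[
1\le C\tau^{1/2}e^{-\tau/36}+Ce^{C\tau}|\bu|^2_{\omega_0},
\]
with $C$ independent of $C_3$. Since $\tau\ge C_3$, we can fix $C_3$ so that the first term on the right is at most $1/2$. We then choose $\varepsilon$ and $h_0$ so that $\tau h\le C_3\max(h_0,\sqrt\varepsilon)$ is as small as required.
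\end{proof}

\subsection{Admissible schemes}\label{ssec:sch}

We now return to the schemes of Sect.~\ref{sec:unf}.

\begin{theorem}\label{th:sch}
Algs.~\ref{alg:fd} and \ref{alg:fe} satisfy Ass.~\ref{ass:main}. Consequently, for every nonempty open set $\omega\subset\Omega$ there are $\varepsilon,h_0,C>0$ such that
\begin{equation}\label{eq:main}
\|u\|_h\le Ce^{C\sqrt\lambda}\,\|\cR_hu\|_{Y_h}\qquad\text{for all }h\le h_0,\quad0\le\lambda\le\varepsilon h^{-2},\quad u\in E_h(\lambda).
\end{equation}
\end{theorem}

\begin{proof}
We take $\kappa\doteq\kappa_0+4\sqrt d$. Property (A3) is trivial for $r$ bounded below, so we only check it for small $r$. By Lem.~\ref{lm:geo}(ii), there is then $s\in h\Z$ with $s\eqsim r$ and the following property. Every $x\in\Omega\setminus\Omega_{2r}$ is joined to $x+se\in\Omega_{2r}$ by a segment contained in $\Omega$, for one of the $2d$ directions $e$.

For Alg.~\ref{alg:fd}, take $\ell=1$, $\bu=u$, $\widehat M=1$ and $\widehat S=\sum_j(2-2\cos\theta_j)$. Consistency, (A1) and (A2) are immediate. To prove (A3), we write $u(x)$ as $u(x+se)$ minus the sum of the increments along the segment, and apply the Cauchy--Schwarz inequality. Each grid edge is used $O(s/h)$ times. Since $b_h\ge0$, summing over $x$ gives $\|u\|_h^2\lesssim|u|^2_{\Omega_{2r}}+r^2a_h(u,u)$.

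For Alg.~\ref{alg:fe}, take $\ell=k^d$ and
\[
\bu(x)\doteq\big(u(x+hi/k)\big)_{i\in\{0,\dots,k-1\}^d}.
\]
Let $S_m$ and $M_m$ be the blocks of the stiffness and mass matrices on the unit grid. Property (A1) is the identity $a_h(u,\phi)=(A_hu,\phi)_h$ for the basis functions in (F2). Property (A2) follows from (F1), (F3) and the equivalence of norms on one cell and on two adjacent cells. Integration along the segments above gives
\[
\|u\|_{L^2(\Omega)}\lesssim\|u\|_{L^2(\Omega_{2r})}+r\|\nabla u\|_{L^2(\Omega)}.
\]
A cell that meets $\Omega_{2r}$ has all its vertices in $\Omega_r$, so $\|u\|_{L^2(\Omega_{2r})}\lesssim|\bu|_{\Omega_r}$. Together with (F3), this proves (A3).

It remains to check Def.~\ref{def:ste}. The quadratic forms of $\widehat S(\theta)$ and $\widehat M(\theta)$ are $\int_{(0,1)^d}|\nabla v|^2$ and $\int_{(0,1)^d}|v|^2$, for continuous piecewise $\mathcal Q_k$ functions with $v(x+m)=e^{im\cdot\theta}v(x)$, $m\in\Z^d$. Thus $\widehat M>0$. The $\beta_j(\theta)$ are Galerkin approximations of the quasi-periodic eigenvalues $|\theta+2\pi m|^2$ of $-\Delta$. The min--max principle gives $\beta_1(\theta)\ge|\theta|^2$ and, if $\ell\ge2$, $\beta_2(0)\ge4\pi^2$. Testing with the multilinear interpolant of $e^{i\theta\cdot x}$ gives
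\[
\beta_1(\theta)\le\sum_{j=1}^d\frac{6(1-\cos\theta_j)}{2+\cos\theta_j}=|\theta|^2+O(|\theta|^4).
\]

Finally, let $\omega_0$ be a ball with closure in $\omega$. For both schemes and small $h$, we have $|\bu|_{\omega_0}\lesssim\|\cR_hu\|_{Y_h}$. Th.~\ref{th:abs} gives \eqref{eq:main}.
\end{proof}

\subsection{Uniform controllability}\label{ssec:con}

We deduce controllability by the telescoping argument of \cite{Mil}, which we include for completeness.

\begin{theorem}\label{th:con}
Consider Alg.~\ref{alg:fd} or Alg.~\ref{alg:fe}, and let $\varepsilon$ and $h_0$ be as in Th.~\ref{th:sch}. There is $C>0$ with the following property. For all $h\le h_0$, $T>0$ and $y_0\in V_h$, there is a control $v$ such that the solution of \eqref{eq:heat} has $y(T)$ orthogonal to $E_h(\varepsilon h^{-2})$, and
\[
\|v\|_{L^2(0,T;Y_h)}\le Ce^{C/T}\|y_0\|_h,\qquad\|y(T)\|_h\le Ce^{C/T}e^{-\varepsilon T/(2h^2)}\|y_0\|_h.
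\]
\end{theorem}

\begin{proof}
Let $\varphi(t)\doteq e^{-tA_h}\varphi_0$, with $\varphi_0\in E_h(\varepsilon h^{-2})$, and let $0<l\le1/2$. For any $\lambda\ge0$, the projection of $\varphi(t)$ onto $E_h(\lambda)$ satisfies \eqref{eq:main}, because it also belongs to $E_h(\varepsilon h^{-2})$. For $t\in[3l/2,2l]$, the rest of $\varphi(t)$ has norm at most $e^{-\lambda l/2}\|\varphi(l)\|_h$. We integrate over this interval and use that $\|\varphi(t)\|_h$ is nonincreasing. For some $C_4\ge1$, we get
\[
\|\varphi(2l)\|_h^2\le C_4e^{C_4\sqrt\lambda}\Big(\frac1l\int_l^{2l}\|\cR_h\varphi\|_{Y_h}^2\,dt+e^{-\lambda l}\|\varphi(l)\|_h^2\Big).
\]
Choose $\sqrt\lambda=6C_4/l$ and put $C_5\doteq18C_4^2$. Then $\lambda l=2C_5/l$ and $C_4e^{C_4\sqrt\lambda}/l\le e^{C_5/l}$. Hence $F(t)\doteq e^{-2C_5/t}\|\varphi(t)\|_h^2$ satisfies
\[
F(2l)-F(l)\le\int_l^{2l}\|\cR_h\varphi\|^2_{Y_h}\,dt.
\]
Let $T_1\doteq\min(T/2,1)$. Summing over $l=2^{-j}T_1$, $j\ge1$, we obtain
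\[
\|\varphi(T_1)\|_h^2\le e^{2C_5/T_1}\int_0^{T_1}\|\cR_h\varphi\|_{Y_h}^2\,dt.
\]
By duality, there is a control on $(0,T_1)$, of norm at most $e^{C_5/T_1}\|y_0\|_h$, for which $y(T_1)$ is orthogonal to $E_h(\varepsilon h^{-2})$. Duhamel's formula gives $\|y(T_1)\|_h\le(1+e^{C_5/T_1})\|y_0\|_h$. We set $v=0$ on $(T_1,T)$. On this interval the orthogonality is preserved, and the solution decays at rate at least $\varepsilon h^{-2}$.
\end{proof}

\subsection{Optimality}\label{ssec:opt}

Kavian's example \cite{Zua} does not require the corners of the square. It persists on the disc along a sequence of mesh sizes.

\begin{proposition}\label{pr:opt}
Let $\Omega\subset\R^2$ be the unit disc, let $\omega$ be disjoint from the line $x_1=x_2$, and let $A_h$ be the five-point Dirichlet Laplacian with $h=(2m^2+1)^{-1/2}$, $m\in\mathbb N$. There is an eigenvector $u$ with eigenvalue $4h^{-2}$ and $\cR_hu=0$. For $y_0=u$, every control gives $\|y(T)\|_h\ge e^{-4T/h^2}\|y_0\|_h$.
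\end{proposition}

\begin{proof}
Set $u(ih,ih)\doteq(-1)^i$ for $|i|\le m$, and $u\doteq0$ elsewhere. These points belong to $\Omega$, whereas $\pm((m+1)h,mh)$ and $\pm(mh,(m+1)h)$ do not. At any grid point of $\Omega$, the values of $u$ at the four neighbors thus sum to zero. Hence $A_hu=4h^{-2}u$. Testing \eqref{eq:heat} with $u$ gives $(y(T),u)_h=e^{-4T/h^2}(y_0,u)_h$.
\end{proof}

Therefore, neither the order $h^{-2}$ of the range in Th.~\ref{th:sch} nor the order $h^{-2}$ of the exponent in the remainder of Th.~\ref{th:con} can be improved in general.

\section{Conclusions}\label{sec:end}

We have proved the Lebeau--Robbiano inequality, up to eigenvalues of order $h^{-2}$, for Cartesian discretizations of the Laplacian on bounded $C^{1,\alpha}$ domains. It yields uniformly bounded controls for the semi-discrete heat equation, with a remainder of the optimal exponential order. The analysis separates the interior from the boundary. In the interior it needs a consistent periodic stencil. Near the boundary it needs only symmetry, the energy bounds in (A2), and control of a thin layer by interior values. For this reason, staircase finite differences and aggregated finite elements of any order are covered by the same proof.

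The result is restricted to constant coefficients and to grids that are uniform away from an $O(h)$ layer. Domains with corners are not covered, since the convexity of the weight must dominate the Hessian of the regularized distance.

\end{document}
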